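\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\d{\mathrm d}
\def\e{\mathrm e}
\def\n{\mathbf n}
\def\I{\mathcal I}
\def\E{\mathcal E}
\def\pa{\partial}
\def\Re{\operatorname{Re}}
\def\supp{\operatorname{supp}}
\def\Pf{\noindent{\bf Proof.} }
\def\QED{\hfill$\blacksquare$\par\vskip 10pt}

\begin{document}
\centerline{\bf\Large Logarithmic gases in a complex potential,}
\centerline{\bf\Large Fisher zeros and the Shapiro--Tater triangle}
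\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\centerline{Abstract.}

We determine the free energy of the $\beta$-ensemble with a complex polynomial potential, for every $\beta>0$ and with no assumption on the number of cuts or on regularity. For almost every potential,
\[
\log|Z_N|=-\tfrac\beta2N^2I+\mathcal O(N\log^2N),
\]
where $I$ is the max--min energy of the associated $S$-curve. A version that holds at every potential is also proved. It follows that the zeros of $Z_N$ in the coupling constants have a limit distribution which, after division by $\beta$, does not depend on the temperature. For the cubic potential they fill the Shapiro--Tater triangle with the same density as the poles of the rational solutions of Painlev\'e II and the level crossings of the exactly solvable quartic oscillator. Cancellation in the oscillatory integral is ruled out by an exact bilinear identity, which pairs the gas with a gas at inverse temperature $-\beta$.

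\tableofcontents

\section{Introduction and results}

The rational solutions of the second Painlev\'e equation
\begin{equation}\tag{PII}
u''=2u^3+tu+n,\qquad n\in\mathbb Z,
\end{equation}
have their poles at the zeros of the Vorob'ev--Yablonskii polynomials $Y_n(t)$. After division by $n^{2/3}$, these zeros fill a curvilinear triangle \cite{BM14,BB15}. Shapiro and Tater \cite{ST22} noticed that the same picture is drawn by the values of $t$ for which the oscillator
\begin{equation}\label{osc}
y''-\big(x^4+tx^2+2(n+1)x\big)y=\Lambda y
\end{equation}
has a repeated eigenvalue with an eigenfunction $p\,\e^{\theta}$, where $\theta=x^3/3+tx/2$ and $p$ is a polynomial of degree $n$. Bertola, Chavez-Heredia and Grava \cite{BCG} derived quantization conditions for both sets and found that they involve the periods of one elliptic curve. A counterpart for Painlev\'e IV is given in \cite{GR26}.

Two results of \cite[\S3.2]{BCG} point to a common origin. First, the zeros of $p$ form a critical point of $\prod_{i<j}(x_i-x_j)\prod_i\e^{\theta(x_i)}$. Second, $p$ satisfies one orthogonality relation too many for the weight $\e^{2\theta}$, so that a Hankel determinant vanishes. By Heine's formula, this determinant is the integral of the square of the same product, in $n+1$ variables. The two results therefore belong to the inverse temperatures $\beta=\infty$ and $\beta=2$ of a logarithmic gas, whose partition function is
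\begin{equation}\label{Z}
Z_N=\int_{\Gamma^N}\prod_{i<j}(x_i-x_j)^\beta\prod_{i=1}^N\e^{-\frac{\beta N}2V(x_i)}\,\kappa(x_i)\,\d x_i .
\end{equation}
This raises the question of whether the pattern survives at other temperatures, where there is no Lax pair to analyse, and of what replaces it for other potentials.

To answer it one must find the size of \eqref{Z} for complex $V$. For real $V$ on the real line the integrand is positive and the asymptotics is known to all orders \cite{BG24}. For complex $V$ the expected answer is the value of a max--min problem for the logarithmic energy, which goes back to Gonchar and Rakhmanov \cite{GR87} and, for matrix models, to David \cite{Da91}. Building on \cite{Ra12}, Kuijlaars and Silva \cite{KS15} proved that this problem has a solution. Integration along it gives an upper bound for $|Z_N|$. The difficulty is the lower bound, since the integrand oscillates and $Z_N$ has many zeros.

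For $\beta=2$, lower bounds come from Riemann--Hilbert analysis of orthogonal polynomials under regularity assumptions \cite{BMo09,Be11,BBDY}. For $\beta\ne2$, the closest result known to us is that of Guionnet, Kozlowski and Little \cite{GKL}, who obtain a full expansion for even integers $\beta$ in the one-cut regime. That regime does not see the triangle, where the relevant curve has positive genus. Here we obtain the leading order for all $\beta>0$ and in all regimes.

\paragraph{Detailed results.}
Let $d\ge3$ and
\[
V(x)=\frac{x^d}d+\sum_{k=1}^{d-2}v_kx^k,\qquad v\in\C^{d-2}.
\]
Every polynomial of degree $d$ has this form up to an affine change of variable and an additive constant. The $d$ sectors where $\Re x^d>0$ are called \emph{valleys}, and those where $\Re x^d<0$ are called \emph{hills}.

The contour $\Gamma$ is a union of disjoint simple arcs $\Gamma_1,\dots,\Gamma_r$, each joining two different valleys. The function $\kappa(x)$ equals a constant $\kappa_j\neq0$ on $\Gamma_j$. When $r=1$, for instance when $\Gamma=\R$, the weight $\kappa$ plays no role and may be ignored in all statements below. The setting of \cite{BCG} is $d=3$, $r=2$, $\beta=2$. Put
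\begin{equation}\label{maxmin}
\I_V(\nu)=\iint\log\frac1{|x-y|}\,\d\nu(x)\d\nu(y)+\int\Re V\,\d\nu,\qquad
I(v)=\sup_T\ \inf_{\supp\nu\subset T}\I_V(\nu).
\end{equation}
Here $\nu$ is a probability measure of compact support, and $T$ runs over the contours that connect the valleys as $\Gamma$ does (Definition \ref{defT}). We prove the following.

\begin{enumerate}
\item For \emph{every} $(v,\kappa)$,
\begin{equation}\label{res1}
\max_{|(v',\kappa')-(v,\kappa)|\le1/N}\log|Z_N(v',\kappa')|=-\frac\beta2N^2I(v)+\mathcal O(\beta N\log N).
\end{equation}
See Theorem \ref{main}. The estimate is uniform for $\beta$ bounded away from zero.

\item For almost every $(v,\kappa)$,
\begin{equation}\label{res2}
\log|Z_N(v,\kappa)|=-\frac\beta2N^2I(v)+\mathcal O(\beta N\log^2N).
\end{equation}
See Theorem \ref{ae}. The exceptional set cannot be removed (Remark \ref{baire}).

\item The zeros of $Z_N$ in $v$, its \emph{Fisher zeros}, counted with weight $2/(\beta N^2)$, converge to the current $-\frac i\pi\pa\bar\pa I$. This current does not depend on $\beta$. See Corollary \ref{zeros}.

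\item For $d=3$ and $r=2$, the restriction of this limit to the Shapiro--Tater triangle is the density of the two lattices of \cite{BCG}. See Theorem \ref{cubic}.
\end{enumerate}
We do not obtain lower order terms, nor the local arrangement of the zeros.

The proof is organized as follows.
\begin{enumerate}
\item In Section \ref{secS} we recall the solution of the max--min problem and draw $N$ arcs $\gamma_k$ across it. With one charge on each arc, the energy never exceeds $N^2I$ by more than $\mathcal O(N\log N)$. This length--area estimate is proved in Appendix \ref{app}.
\item In Section \ref{secB} we prove an identity which pairs the moments of \eqref{Z} with integrals of the \emph{reciprocal} integrand over $\gamma_1\times\dots\times\gamma_N$. An upper bound for the latter is then a lower bound for one of the former.
\item In Section \ref{secM} we bound those moments by values of $Z_N$ at nearby couplings.
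\item In Section \ref{secF} we deduce the results.
\end{enumerate}

The identity of Section \ref{secB} is an explicit twisted period relation in the sense of Cho and Matsumoto \cite{CM95}; see \cite{MMT00} for confluent versions. For $N=1$ it is the classical bilinear concomitant, used for matrix models in \cite{Be07}. Dual cycles are also familiar from the saddle point method in many variables \cite{Ph83}. What we add is a form of the relation in which every term can be controlled as the dimension grows, together with the estimate on the dual cycle.

Throughout, $\beta_0>0$ is fixed, $\beta\ge\beta_0$ may depend on $N$, and $N$ is large. The constants $c,C>0$ may depend on $d$, $\Gamma$, $\beta_0$ and $(v,\kappa)$, but not on $N$ or $\beta$.

\section{Link to the max--min problem}\label{secS}

\subsection{The integral}
We take the arcs $\Gamma_j$ smooth and oriented. Outside a compact set they are half-lines parallel to the bisectors of the valleys.

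The $N$-tuples of distinct points of $\Gamma$ form finitely many contractible components. The symmetric group permutes them, and its orbits are indexed by the occupation numbers $\n=(n_1,\dots,n_r)$ of the arcs. On each orbit we fix a continuous and symmetric determination of $\arg\Delta^2$, where $\Delta=\prod_{i<j}(x_i-x_j)$. This defines
\[
w(x)=(\Delta^2)^{\beta/2}\,\e^{-\sum_iW(x_i)},\qquad W=\frac{\beta N}2V .
\]
The results hold for any choice of these determinations. Let $w_\n$ equal $w$ on the orbit $\n$ and zero elsewhere. Then \eqref{Z} means
\[
Z_N(v,\kappa)=\sum_\n\kappa^\n Z_\n(v),\qquad Z_\n=\int_{\Gamma^N}w_\n\,\d x .
\]
This is an entire function of $(v,\kappa)$.

An isotopy of the system of arcs, in which the half-lines move parallel to themselves, does not change $Z_\n$. This follows from Stokes' theorem, because $w\,\d x$ is closed, decays at infinity and vanishes on the diagonals. Finally, $|w|=\e^{-\beta\E/2}$, where
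\[
\E(x)=\sum_{i\ne j}\log\frac1{|x_i-x_j|}+N\sum_i\Re V(x_i).
\]

\subsection{$S$-curves}
We write $P^\nu(x)=-\int\log|x-s|\,\d\nu(s)$ for the potential of a measure, and $\I_0$ for its energy without external field.

\begin{definition}\label{defT}
An \emph{admissible forest} is a finite forest $T\subset\C$, with piecewise $C^1$ edges, that has the following properties.
\begin{itemize}
\item Its unbounded edges end along the bisectors of the valleys reached by $\Gamma$, one for each such valley.
\item For each $j$, the two valleys of $\Gamma_j$ are joined by a path in $T$, and $T$ is the union of these $r$ paths.
\end{itemize}
The supremum in \eqref{maxmin} is taken over admissible forests.
\end{definition}

\begin{definition}
An \emph{$S$-pair} $(\mu,T)$ consists of an admissible forest $T$ and a probability measure $\mu$, supported on finitely many compact analytic arcs in $T$, with two properties. First, off $\supp\mu$,
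\begin{equation}\label{R}
\Big(\frac{V'(x)}2+\int\frac{\d\mu(s)}{s-x}\Big)^2=R(x)
\end{equation}
for a polynomial $R$. Second, for some constant $\ell$, the function $U=2P^\mu+\Re V-\ell$ vanishes on $\supp\mu$ and is nonnegative on $T$.
\end{definition}

By \eqref{R} the Cauchy transform of $\mu$ is bounded, so $P^\mu$ is Lipschitz on $\C$. Expanding the energy about $\mu$ gives
\begin{equation}\label{expand}
\I_V(\nu)=\I_V(\mu)+\int U\,\d\nu+\I_0(\nu-\mu).
\end{equation}
The last term is positive unless $\nu=\mu$.

\begin{proposition}\label{exist}
For every $v$ there is an $S$-pair with $\I_V(\mu)=I(v)$.
\end{proposition}
\Pf
The arcs $\Gamma_j$ are disjoint, so the groups of valleys that they link form a noncrossing partition. For such a partition, the main theorem of \cite{KS15} concerns a class of finite unions of $C^1$ arcs that connect the valleys of each block. This class contains our admissible forests. The theorem states that some contour $\Gamma_0$ of the class maximizes the minimal energy, and that its equilibrium measure $\mu$ is supported on finitely many analytic arcs and satisfies \eqref{R}.

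The Euler--Lagrange conditions and the continuity of $P^\mu$ give $U=0$ on $\supp\mu$ and $U\ge0$ on $\Gamma_0$. Near a zero of $U$, choose a conformal coordinate $z$ in which $R\,\d x^2=(\d z^{j/2})^2$. On each sector cut out by $\supp\mu$ we then have $U=\pm2\Re z^{j/2}$. So $\{U\ge0\}$ is locally a finite union of sectors and segments, and its components are connected by piecewise analytic arcs.

Since $\Gamma_0\subset\{U\geq0\}$, and $U>0$ far out in the valleys, we can extract an admissible forest $T\subset\{U\ge0\}$. By \eqref{expand}, the equilibrium measure of $T$ has energy at least $\I_V(\mu)$, with equality only if it is $\mu$. The maximality of $\Gamma_0$ forces equality. Hence $\supp\mu\subset T$ and $I(v)=\I_V(\mu)$.
\QED

For the rest of this section we fix any $S$-pair and write $\I=\I_V(\mu)$.

\begin{lemma}\label{lower}
For all $x\in\C^N$,
\[
\E(x)\ge N^2\I+N\sum_iU(x_i)-N\log N-CN .
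\]
\end{lemma}
\Pf
Let $\nu$ be the average of the uniform measures on the circles of radius $1/N$ about the $x_i$. The logarithmic kernel is superharmonic, so
\[
\sum_{i\ne j}\log\frac1{|x_i-x_j|}\ge N^2\I_0(\nu)-N\log N .
\]
Since $\I_0(\nu-\mu)\ge0$ and $P^\mu$ is Lipschitz,
\[
N^2\I_0(\nu)\ge2N\sum_iP^\mu(x_i)-N^2\I_0(\mu)-CN .
\]
It remains to add $N\sum_i\Re V(x_i)$ and to note that $\ell-\I_0(\mu)=\I$.
\QED

\subsection{Transversal arcs}
Lemma \ref{lower} says that charges moving along $T$ cannot lower the energy much below $N^2\I$. The next proposition says that charges moving across $T$, each on its own track, cannot raise it much above that value.

\begin{proposition}\label{dual}
There are disjoint simple analytic arcs $\gamma_1,\dots,\gamma_N$ with the following properties, where $y_k$ denotes any point of $\gamma_k$.
\begin{enumerate}
\item[(a)] The arc $\gamma_k$ crosses $T$ transversally at one smooth point of an edge, and $U<0$ on the rest of $\gamma_k$. Each end of $\gamma_k$ goes to infinity asymptotically tangent to the bisector of a hill, and $\Re V(y_k)\le C-c|y_k|^d$.
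\item[(b)] $|y_k-y_l|\ge cN^{-1}(1+|y_k|)^{1-d}$ for $l\ne k$.
\item[(c)] $\E(y)\le N^2\I+CN\log N-\sum_k|y_k|^d$.
\item[(d)] $\int_{\gamma_k}(1+|y|)^{d-1}\e^{-\beta_0|y|^d/2}\,|\d y|\le CN$.
\end{enumerate}
\end{proposition}

The arcs are gradient lines of $U$ that divide $\mu$ into nearly equal parts. When the charges slide along them, the second term of \eqref{expand} is negative and the third is positive. By \eqref{R}, the two sides of the support carry equal flux, and this makes the second term at least as large in size as the third. The proof is in Appendix \ref{app}.

\begin{lemma}\label{position}
After an isotopy, $\Gamma$ has the following properties.
\begin{enumerate}
\item[(i)] On $\Gamma$ we have $U\ge-1/N$ and $U\ge c|x|^d-C$. The length of $\Gamma$ in $|x|\le\rho$ is at most $C(1+\rho)$.
\item[(ii)] Each $\gamma_k$ meets $\Gamma$. It meets each $\Gamma_j$ at most once, and transversally.
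\end{enumerate}
\end{lemma}
\Pf
A thin neighbourhood of a component of $T$ is a topological disc, and the ends of the arcs $\Gamma_j$ do not interlace. We can therefore draw in these discs $r$ disjoint smooth arcs that run parallel to the $r$ paths of $T$ and have the same ends as the $\Gamma_j$, in the same cyclic order. Two systems of disjoint arcs in the plane with the same ends are isotopic.

If the neighbourhood is thin enough, (i) holds. So does (ii), by Proposition \ref{dual}(a) and because every edge of $T$ lies on one of the paths.
\QED

\section{A bilinear identity}\label{secB}

Let $\Gamma$ and $\gamma=\gamma_1\times\dots\times\gamma_N$ be as above. Let $w^\vee(y)$ be a continuous determination of $w$ on $\gamma$. With $e_1,\dots,e_N$ the standard basis, define the symmetric matrix
\begin{equation}\label{B}
B(x,y)=\sum_i\frac{W'(x_i)-W'(y_i)}{x_i-y_i}\,e_ie_i^{\mathsf T}
+\beta\sum_{i<j}\frac{(e_i-e_j)(e_i-e_j)^{\mathsf T}}{(x_i-x_j)(y_i-y_j)} .
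\end{equation}
It is a matrix of divided differences: direct substitution gives
\begin{equation}\label{divided}
\nabla\log w(x)-\nabla\log w(y)=-B(x,y)\,(x-y).
\end{equation}
The kernel of our identity is
\[
K(x,y)=\frac1{N!}\sum_{\sigma\in S_N}\det B(\sigma x,y).
\]

\begin{lemma}\label{kernel}
The function $K$ is a polynomial in $x$, of degree at most $d-2$ in each $x_i$. For $y\in\gamma$, its coefficients are bounded by $\beta^NN^{CN}\prod_k(1+|y_k|)^{d-1}$.
\end{lemma}
\Pf
The term of \eqref{B} that is singular at $x_i=x_j$ has rank one. Hence every minor of $B$ becomes a polynomial in $x$ after multiplication by $\Delta(x)$. So $\Delta K$ is an antisymmetric polynomial in $x$, and it is divisible by $\Delta$.

As $x_i\to\infty$, only the entry $B_{ii}$ grows, and it is $\mathcal O(x_i^{d-2})$. This gives the degree.

On the torus $|x_i|=i$, $1\le i\le N$, we have $|x_i-x_j|\ge1$. By Proposition \ref{dual}(b), the entries of row $k$ of $B(\sigma x,y)$ then have absolute sum at most $\beta N^C(1+|y_k|)^{d-1}$. The determinant is bounded by the product of these sums. Cauchy's inequality on the torus finishes the proof.
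\QED

\begin{theorem}\label{bilinear}
For every $\beta>0$ and every $\n$,
\begin{equation}\label{identity}
\int_\gamma\int_{\Gamma^N}K(x,y)\,\frac{w_\n(x)}{w^\vee(y)}\,\d x\,\d y=(2\pi i)^N\sum_a\varepsilon(a)\,\frac{w_\n(a)}{w^\vee(a)} .
\end{equation}
The sum is over the tuples $a$ with $a_k\in\Gamma\cap\gamma_k$, and $\varepsilon(a)=\pm1$ is the product of the local intersection signs.
\end{theorem}
\Pf
Keep $W$ fixed, and let the parameter $\beta$ in the exponent of $\Delta$ and in \eqref{B} be complex. The arguments of the differences $x_i-x_j$ are bounded, because the $\Gamma_j$ are smooth and eventually straight. So are those of the $y_k-y_l$, because the ends of the $\gamma_k$ are disjoint graphs over the bisectors of the hills. By Proposition \ref{dual}(a),(b) and Lemma \ref{kernel}, both sides of \eqref{identity} are holomorphic in $\Re\beta>0$. We may therefore assume $\Re\beta>2$.

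Put $F=w_\n(x)/w^\vee(y)$. The product of $F$ with any minor of $B$ is now of class $C^1$ on $\Gamma^N\times\gamma$, including the diagonals, and it decays rapidly together with its derivatives. Since $w_\n$ is symmetric, we may replace $K$ by $\det B$.

Let $B^{(k)}$ be the upper left $k\times k$ block of $B$. Given points $a_j\in\Gamma\cap\gamma_j$ for $j>k$, freeze $x_j=y_j=a_j$ for these $j$ and set
\[
J_k(a_{k+1},\dots,a_N)=\int\det B^{(k)}\,F\,\prod_{i\le k}\d x_i\,\d y_i .
\]
Then $J_N$ is the left side of \eqref{identity}, and $J_0(a)=w_\n(a)/w^\vee(a)$. It suffices to prove that
\begin{equation}\label{step}
J_k(a_{k+1},\dots,a_N)=2\pi i\sum_{a_k\in\Gamma\cap\gamma_k}\pm J_{k-1}(a_k,\dots,a_N).
\end{equation}

Let $z=x-y$ and $D_i=\pa_{x_i}+\pa_{y_i}$, so that $D_iz_j=0$. Since $z_j=0$ for $j>k$, formula \eqref{divided} gives
\[
D_iF=-F\sum_{j\le k}B_{ij}z_j\qquad(i\le k).
\]
Let $A_i$ be the cofactor of the entry $(k,i)$ of $B^{(k)}$. Then $\sum_iA_iB_{ij}=\delta_{kj}\det B^{(k)}$ for $j\le k$.

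Each term of \eqref{B} has the form $f\,ee^{\mathsf T}$, where $e$ is a constant vector and $(D_lf)_l$ is a multiple of $e$. Hence $D_lB_{ij}$ is symmetric in its three indices, and Piola's identity gives $\sum_iD_iA_i=0$. Altogether,
\begin{equation}\label{exact}
\det B^{(k)}\,F=-\sum_{i\le k}\frac{D_i(A_iF)}{z_k}.
\end{equation}

The factor $1/z_k$ is locally integrable on the surface $\Gamma\times\gamma_k$, because the crossings are transversal. The terms of \eqref{exact} with $i<k$ are derivatives in $x_i$ and $y_i$, and integrate to zero by Fubini's theorem. For the term $i=k$, fix the other variables and note that
\[
-\frac{D_k(A_kF)}{z_k}\,\d x_k\wedge\d y_k=\d\Big(A_kF\,\frac{\d z_k}{z_k}\Big).
\]
Remove a small disc about each crossing and apply Stokes' theorem. Each crossing contributes $\pm2\pi i$ times the value of $A_kF$ at $x_k=y_k=a_k$, with the sign given by the orientation. Since $A_k=\det B^{(k-1)}$, this is \eqref{step}.
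\QED

\section{A study of the moments}\label{secM}

Write $\langle f\rangle=\int_{\Gamma^N}fw_\n\,\d x$, without normalization. Let $\mathcal M$ be the maximum of $|Z_N|$ on the ball of radius $1/N$ about $(v,\kappa)$. The loop equations reduce all moments to derivatives of $Z_\n$ in $v$; see for instance \cite{Ey19}. We need to know the cost of this reduction.

\begin{lemma}\label{moments}
If $0\le\alpha_i\le d-2$ for all $i$, then $|\langle x_1^{\alpha_1}\cdots x_N^{\alpha_N}\rangle|\le N^{CN}\mathcal M$.
\end{lemma}
\Pf
Let $p_k=\sum_ix_i^k$, with $p_0=N$, and give $p_k$ the degree $k$. Since $w_\n$ is symmetric, we may average $x^\alpha$ over $S_N$. M\"obius inversion over set partitions expresses this average as a combination of monomials in $p_1,p_2,\dots$. These have degree at most $(d-2)N$, and the coefficients have absolute sum at most $N^N$.

Let $f$ be such a monomial and let $k\ge0$. The function $x_i^kfw_\n$ is absolutely continuous in $x_i$, because $\beta>0$. Integrating $\sum_i\pa_i(x_i^kfw_\n)$ gives
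\begin{align*}
\frac{\beta N}2\Big\langle f\Big(p_{k+d-1}+\sum_{j=1}^{d-2}jv_j\,p_{k+j-1}\Big)\Big\rangle
=\Big\langle\sum_ix_i^k\pa_if+\Big(1-\frac\beta2\Big)k\,p_{k-1}f+\frac\beta2f\sum_{j=0}^{k-1}p_jp_{k-1-j}\Big\rangle .
\end{align*}
Note that $\sum_ix_i^k\pa_ip_l=l\,p_{k+l-1}$. So a monomial of degree at most $(d-2)N$ that contains some $p_l$ with $l\ge d-1$ can be replaced, inside $\langle\cdot\rangle$, by a combination of monomials of strictly lower degree. The coefficients of this combination have absolute sum at most $N^C$.

After at most $(d-2)N$ rounds only $p_1,\dots,p_{d-2}$ remain, at a total cost of $N^{CN}$. For these,
\[
\langle p_1^{q_1}\cdots p_{d-2}^{q_{d-2}}\rangle=\Big(\frac{-2}{\beta N}\Big)^{|q|}\pa_v^qZ_\n,\qquad|q|\le(d-2)N .
\]
Finally, $Z_\n$ is a coefficient of $Z_N$, which is a polynomial of degree $N$ in $\kappa$. Cauchy's inequalities on a polydisc of radius $c/N$ about $(v,\kappa)$ give $|\pa_v^qZ_\n|\le N^{CN}\mathcal M$.
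\QED

\section{The free energy and the zeros}\label{secF}

\subsection{The free energy}
Let $\mathcal P=\C^{d-2}\times(\C\setminus\{0\})^r$, and let $\mathbb B(p,\rho)$ denote a closed ball.

\begin{theorem}\label{main}
For every $p=(v,\kappa)\in\mathcal P$ there is $C=C(p)$ such that, for all $N\ge C$, $\beta\ge\beta_0$ and $1\le\rho\le5$,
\[
\Big|\max_{\mathbb B(p,\rho/N)}\log|Z_N|+\frac\beta2N^2I(v)\Big|\le C\beta N\log N .
\]
Moreover, every $S$-pair has energy $I(v)$.
\end{theorem}
\Pf
Fix an $S$-pair, of energy $\I$, and place $\Gamma$ as in Lemma \ref{position}.

\emph{Upper bound.} Moving $v$ by at most $5/N$ multiplies $|w|$ by at most $\exp\big(C\beta\sum_i(1+|x_i|^{d-2})\big)$. By Lemma \ref{position}(i), we have $NU\ge U-1\ge c|x|^d-C$ on $\Gamma$. Lemma \ref{lower} therefore gives, on $\mathbb B(p,5/N)$,
\begin{align*}
|Z_N|&\le\e^{-\frac\beta2N^2\I+C\beta N\log N}\Big(C\int_\Gamma\e^{\beta(C+C|x|^{d-2}-c|x|^d)}\,|\d x|\Big)^N\\
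&\le\e^{-\frac\beta2N^2\I+C\beta N\log N}.
\end{align*}

\emph{Lower bound.} For each $k$, let $a_k$ be the point of $\Gamma\cap\gamma_k$ that lies on the arc $\Gamma_j$ of smallest index. Let $\n$ be the occupation numbers of this tuple. By Lemma \ref{position}(ii), any other tuple has a larger sum of indices, and hence different occupation numbers. So the right side of \eqref{identity} has a single nonzero term, of modulus $(2\pi)^N$.

On the left side, $K$ has at most $(d-1)^N$ monomials. By Lemmas \ref{kernel} and \ref{moments}, and then Proposition \ref{dual}(c),(d),
\begin{align*}
(2\pi)^N&\le\beta^NN^{CN}\mathcal M\int_\gamma\prod_k(1+|y_k|)^{d-1}\,\e^{\beta\E(y)/2}\,|\d y|\\
&\le\mathcal M\,\e^{\frac\beta2N^2\I+C\beta N\log N}.
\end{align*}

This proves the estimate with $\I$ in place of $I(v)$. Since $Z_N$ does not depend on the $S$-pair, all $S$-pairs have the same energy. By Proposition \ref{exist}, that energy is $I(v)$.
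\QED

\begin{theorem}\label{ae}
For any sequence $\beta=\beta_N\ge\beta_0$, the estimate \eqref{res2} holds for almost every $(v,\kappa)\in\mathcal P$.
\end{theorem}
\Pf
We use the following estimate \cite[\S4.4]{Ho90}. If $\psi$ is plurisubharmonic in the unit ball of $\C^D$, with $\psi(0)=0$ and $\psi<1$, then $\int_{|z|<1/2}\e^{-\psi}$ is bounded by a constant that depends only on $D$. Here $D=d-2+r$.

For an integer $m$, let $\mathcal P_m$ be the set of $p\in\mathcal P$ with $|p|\le m$ and $C(p)\le m$. These sets exhaust $\mathcal P$, so it suffices to treat one of them. For $N\ge m$ put
\[
f=\log|Z_N|,\qquad g(p)=-\frac\beta2N^2I(v),\qquad L=2m\beta N\log N .
\]
Cover $\mathcal P_m$ by $\mathcal O(N^{2D})$ balls $\mathbb B(p,1/N)$ with centres $p\in\mathcal P_m$.

Consider one of these balls. It contains a point $p_0$ with $f(p_0)\ge g(p)-L/2$. On $\mathbb B(p_0,4/N)\subset\mathbb B(p,5/N)$ we have $f\le g(p)+L/2$. Apply the quoted estimate on $\mathbb B(p_0,4/N)$ to $\psi=(f-f(p_0))/(2L)$. It shows that
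\[
f\ge g(p)-L/2-4L\log N
\]
on $\mathbb B(p,1/N)$, outside a set of measure $\mathcal O(N^{-2D-2})$.

If $p'\in\mathcal P_m\cap\mathbb B(p,1/N)$, then the ball of radius $1/N$ about either point lies in the ball of radius $5/N$ about the other. Hence $|g(p')-g(p)|\le L$, by Theorem \ref{main}. So $f\ge g-\mathcal O(L\log N)$ on $\mathcal P_m$, outside a set of measure $\mathcal O(N^{-2})$.

The Borel--Cantelli lemma gives the lower bound in \eqref{res2}. The upper bound is contained in Theorem \ref{main}.
\QED

\begin{remark}\label{even}
Suppose that $\beta$ is an even integer, so that $w$ is single valued. We can then sum \eqref{identity} over $\n$ with the weights $\kappa^\n$. The right side becomes $(2\pi i)^N\prod_k\sum_j\pm\kappa_j$, where $j$ runs over the arcs met by $\gamma_k$. If no nonempty signed sum of the $\kappa_j$, each used at most once, vanishes, then $\kappa$ can be kept fixed in Theorem \ref{main}. All the results below then hold for that $\kappa$.
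\end{remark}

\subsection{The zeros}
For an $S$-pair put $M_k=\int x^k\,\d\mu$. By \eqref{R}, the moments $M_1,\dots,M_{d-2}$ determine $R$.

\begin{corollary}\label{zeros}
For almost every $\kappa$, and for every $\kappa$ if $r=1$, the following hold as $N\to\infty$.
\begin{enumerate}
\item $\frac2{\beta N^2}\log|Z_N(\cdot,\kappa)|\to-I$ in $L^1_{\rm loc}(\C^{d-2})$.
\item The zero divisors satisfy $\frac2{\beta N^2}[Z_N(\cdot,\kappa)=0]\to-\frac i\pi\pa\bar\pa I$ in the sense of currents.
\item For $1\le k\le d-2$, the expectation of $\frac1N\sum_ix_i^k$ in the normalized complex measure \eqref{Z} converges in $L^1_{\rm loc}$ to $2\pa I/\pa v_k$. For almost every $v$ this limit equals $M_k$, for every $S$-pair.
\end{enumerate}
\end{corollary}
\Pf
The functions $u_N=\frac2{\beta N^2}\log|Z_N(\cdot,\kappa)|$ are plurisubharmonic. They are locally bounded above, uniformly in $N$, because $|\Delta|\le\prod_i(1+|x_i|)^{N-1}$. By Theorem \ref{ae} and Fubini's theorem, they converge to $-I$ almost everywhere.

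A sequence of subharmonic functions that is locally bounded above, and does not tend to $-\infty$, has a subsequence converging in $L^1_{\rm loc}$; the gradients then converge in $L^1_{\rm loc}$ as well \cite[\S3.2]{Ho94}. This proves the first assertion. The second follows by the Poincar\'e--Lelong formula. The expectation in the third equals $-2\pa u_N/\pa v_k$, which gives its convergence.

To identify the limit, fix an $S$-pair at $v$ and let $V_\delta=\sum_k\delta_kx^k$, with $|\delta|\le1$. Choose a smooth cutoff $0\le\chi\le1$, equal to $1$ on a disc that contains $\supp\mu$ and outside which $|V_\delta|\le U$ on $T$. For $\nu$ supported on $T$, \eqref{expand} gives
\[
\I_{V+V_\delta}(\nu)\ge I(v)+\Re\int V_\delta\,\d\mu+\int\chi\Re V_\delta\,\d(\nu-\mu)+\I_0(\nu-\mu).
\]
By the Cauchy--Schwarz inequality for the Dirichlet integral, the third term is at least $-C|\delta|\,\I_0(\nu-\mu)^{1/2}$. Hence
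\[
I(v+\delta)\ge I(v)+\Re\sum_k\delta_kM_k-C|\delta|^2 .
\]
The function $I$ belongs to $W^{1,1}_{\rm loc}$, so it is approximately differentiable almost everywhere. At such points the last inequality forces $2\pa I/\pa v_k=M_k$.
\QED

\subsection{Comparison with the two lattices}
Now let $V=x^3/3+vx$, and let $\Gamma$ consist of two arcs that join one valley to the other two. The curve \eqref{R} takes the form
\[
R=\tfrac14(x^2+v)^2-x-M,\qquad M=M_1 .
\]
Let $\mathfrak T$ be the set of $v$ with the following property: for some $M$, this quartic has four simple zeros, and one of them is joined to each of the other three by an arc on which $\sqrt R\,\d x$ is imaginary. We call these arcs the \emph{legs} of the tripod, and put
\[
\mu_j=\frac1\pi\int_{\text{leg }j}|\sqrt R\,\d x|,\qquad j=1,2,3 .
\]

The substitution $x=-2^{1/3}z$, $s=2^{1/3}v$ turns $R\,\d x^2$ into the differential $(z^4+sz^2+2z+E)\,\d z^2$ of \cite{BCG}, with $E=s^2/4-2^{2/3}M$. The set $\mathfrak T$ becomes the elliptic region of \cite[\S5.4]{BCG}, that is, the Shapiro--Tater triangle. In its bulk, the quantization conditions of \cite[\S5.3]{BCG} place the numbers $n\mu_j$ at the integers, up to bounded shifts. This applies both to the zeros of $Y_n$ and to the level crossings of \eqref{osc}. To leading order, each of the two lattices thus has density $n^2|\d\mu_1\wedge\d\mu_2|$.

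\begin{theorem}\label{cubic}
The set $\mathfrak T$ is open, and $(\mu_1,\mu_2)$ are local real analytic coordinates on it. For every $\beta>0$ and almost every $\kappa$,
\[
\frac2{\beta N^2}\sum_{Z_N(v,\kappa)=0}\delta_v\longrightarrow|\d\mu_1\wedge\d\mu_2|\qquad\text{vaguely on }\mathfrak T,
\]
where the zeros are counted with multiplicity.
\end{theorem}
\Pf
We first show that a tripod gives an $S$-pair. Off the tripod, $R$ has the square root
\[
y=\tfrac12(x^2+v)-x^{-1}-Mx^{-2}+\mathcal O(x^{-3}).
\]
The function $U=2\Re\int y\,\d x$, integrated from the centre, is single valued and vanishes on the tripod. Since $y$ changes sign across a leg, $U$ has the same sign on both sides of it. Going round the centre, we see that this sign is the same for all three legs. So the Laplacian of $U$ is a measure of constant sign. The expansion of $y$ then shows that $U=2P^\mu+\Re V-\ell$, where $\mu$ is a probability measure on the tripod with first moment $M$.

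From each outer vertex starts a gradient line on which $U$ increases to $+\infty$, and it ends in a valley. These three valleys are distinct. Otherwise two of the lines and two legs would bound a region that contains no far part of a hill, while a descending gradient line entering this region from a leg has $U<0$ and must end in a hill. Straightening the tails of the three lines gives an admissible forest, and hence an $S$-pair.

The cycles around the first two legs form a homology basis of the elliptic curve $y^2=R$, and the periods of $y\,\d x$ on them are $2\pi i\mu_1$ and $2\pi i\mu_2$. The derivatives of these periods in $v$ and $M$ are
\[
\eta_j=\oint_j\frac{(x^2+v)\,\d x}{4y},\qquad\omega_j=-\oint_j\frac{\d x}{2y}.
\]
Since $\omega_1/\omega_2\notin\R$, the condition that both periods remain imaginary determines $M$ locally as a real analytic function of $v$. The third period then stays imaginary too, by the residue at infinity. Each leg persists as a straight segment of the flat metric $|R|\,|\d x|^2$, with its direction given by its period. So $\mathfrak T$ is open, and
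\begin{equation}\label{dmu}
2\pi i\,\d\mu_j=\eta_j\,\d v+\omega_j\,\d M .
\end{equation}

At the two points over infinity, the integrands of $\eta_j$ and $\omega_j$ are $\pm(\frac12+\mathcal O(x^{-3}))\,\d x$ and $\mp(x^{-2}+\mathcal O(x^{-4}))\,\d x$. Riemann's bilinear relation gives $\eta_1\omega_2-\eta_2\omega_1=\pm2\pi i$, as in \cite[\S5.5]{BCG}. Taking the wedge product of the two equations \eqref{dmu}, we find
\[
|\d\mu_1\wedge\d\mu_2|=\frac1\pi\Big|\frac{\pa M}{\pa\bar v}\Big|\,\d A,
\]
where $\d A$ is the area element of the $v$-plane.

This density does not vanish. If it did at some point, the real forms $\d\mu_j$ would be of type $(1,0)$ there, and hence zero. Then \eqref{dmu} would contradict the bilinear relation.

Finally, Corollary \ref{zeros} gives $2\pa I/\pa v=M$. The limit distribution of the zeros is therefore the positive measure $-\frac1\pi\frac{\pa M}{\pa\bar v}\,\d A$, which is the density just computed.
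\QED

\begin{remark}\label{baire}
By Theorem \ref{cubic}, every disc in $\mathfrak T$ contains zeros of $Z_N$ for all large $N$. So for each $m$, the set of $v$ such that $\log|Z_N|<-mN^2$ for some $N\ge m$ is open and dense in $\mathfrak T$. By Baire's theorem, $\liminf N^{-2}\log|Z_N|=-\infty$ on a residual subset of $\mathfrak T$. Thus the maximum in \eqref{res1} and the exceptional set in \eqref{res2} are both necessary.
\end{remark}

\appendix
\section{The energy on the transversal arcs}\label{app}

We fix an $S$-pair and use the flat coordinate $\zeta=\xi+i\eta$ defined by $\d\zeta^2=R\,\d x^2$. The argument is a form of the length--area method \cite{St84}.

\begin{lemma}\label{strips}
After the removal of finitely many points, $\supp\mu$ is a finite disjoint union of open analytic arcs $\sigma$, each contained in an edge of $T$. For each $\sigma$, the inverse of the flat coordinate is a conformal embedding of the strip $0<\eta<\pi\mu(\sigma)$ into $\C$. It maps the segment $\xi=0$ onto $\sigma$, and in this coordinate
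\[
\d\mu=\frac{\d\eta}\pi,\qquad U=-2|\xi| .
\]
The images of different strips are disjoint.
\end{lemma}
\Pf
Off the support we have $(\pa U/\pa x)^2=R$, so locally $U=\pm2\xi+\text{const}$. Take a smooth point of the support where $R\ne0$. Near it, $U$ vanishes on the support and is superharmonic but not harmonic. Hence $U=-2|\xi|$, once $\xi$ is normalized to vanish on the support. The Laplacian of $U$ is $-4\pi\mu$, which gives $\d\mu=\d\eta/\pi$.

Follow the trajectory $\eta=\text{const}$ from this point in both directions. Along it $U$ decreases, so it does not return to the support. The flat metric is complete at infinity, so the trajectory continues for all $\xi\in\R$ unless it reaches a zero of $R$. Only finitely many trajectories end at zeros of $R$, and each meets the support at most once.

Remove these meeting points, the zeros of $R$, the singular points of the support and the vertices of $T$. The remaining arcs give holomorphic immersions of strips. From a point where $U<0$ there is only one way to ascend the gradient of $U$. Hence the immersions are injective and have disjoint images.
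\QED

\subsection{Proof of Proposition \ref{dual}}
Choose integers $N_\sigma$ with sum $N$ and $|N_\sigma-N\mu(\sigma)|\le1$. Cut the strip of $\sigma$ into $N_\sigma$ strips of equal width. We obtain disjoint strips $S_1,\dots,S_N$, with masses and widths
\[
m_k=\frac1N+\mathcal O(N^{-2}),\qquad h_k=\pi m_k .
\]
Let $\gamma_k$ be the middle line of $S_k$. For $y_k\in\gamma_k$, let $\xi_k$ be its coordinate.

\paragraph{Proof of (a), (b) and (d).}
The first sentence of (a) follows from Lemma \ref{strips}. Every path from $\supp\mu$ to $y_k$ has flat length at least $c|y_k|^d-C$. Together with $U=-2|\xi|$, this gives
\begin{equation}\label{xi}
c|y_k|^d-C\le|\xi_k|\le C(1+|y_k|^d).
\end{equation}
Hence $\Re V=U+\ell-2P^\mu\le C-c|y_k|^d$ on $\gamma_k$. Far out, $\zeta\sim\pm x^d/(2d)$ and $\eta$ is constant. So each end of $\gamma_k$ is asymptotically tangent to the bisector of a hill.

Put $\varrho_k=h_k/(4|R(y_k)|^{1/2})$. The flat disc of radius $h_k/2$ about $y_k$ lies in $S_k$. By Koebe's theorem, $S_k$ contains the Euclidean disc of radius $\varrho_k/2$ about $y_k$. This disc contains no zero of $R$ and no $y_l$ with $l\neq k$. Therefore
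\begin{equation}\label{koebe}
cN^{-1}(1+|y_k|)^{1-d}\le\varrho_k\le C(1+|y_k|),\qquad|y_k-y_l|\ge\varrho_k/2 .
\end{equation}
This proves (b). It also gives $|\d y|=4\varrho_kh_k^{-1}\,\d\xi\le CN(1+|y|)\,\d\xi$ on $\gamma_k$. With \eqref{xi}, this proves (d).

\paragraph{The smeared charges.}
Let $\nu_k$ be the uniform probability measure on the flat circle of radius $h_k/4$ about $y_k$, and put $\nu=\sum_km_k\nu_k$. Let $\lambda_k$ be the normalized restriction of $\mu$ to $S_k$, so that $\mu=\sum_km_k\lambda_k$. We claim that
\begin{equation}\label{key}
\I_V(\nu)\le\I+C/N .
\end{equation}

We first show that every Lipschitz function $f$ satisfies
\begin{equation}\label{resist}
\Big|\int f\,\d(\nu_k-\lambda_k)\Big|^2\le\Big(\frac{|\xi_k|}{h_k}+C\Big)\int_{S_k}|\nabla f|^2 .
\end{equation}
The Dirichlet integral is conformally invariant, so we work in the flat strip. Say $\xi_k\ge0$, and let $\bar f(\xi)$ be the mean of $f$ on a cross-section. If $\xi_k\le h_k$, then \eqref{resist} follows from the trace and Poincar\'e inequalities on the box $|\xi|<2h_k$; their constants are scale invariant. If $\xi_k>h_k$, put $\xi'=\xi_k-h_k$. Then
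\begin{align*}
|\bar f(\xi')-\bar f(0)|&\le(\xi'/h_k)^{1/2}\,\|\nabla f\|_{L^2(0<\xi<\xi')},\\
\Big|\int f\,\d\nu_k-\bar f(\xi')\Big|&\le C\,\|\nabla f\|_{L^2(|\xi-\xi_k|<h_k)} .
\end{align*}
The two regions are disjoint, and the Cauchy--Schwarz inequality gives \eqref{resist}.

Now take $f=P^{\nu-\mu}$, for which
\[
\I_0(\nu-\mu)=\int f\,\d(\nu-\mu)=\frac1{2\pi}\int_\C|\nabla f|^2 .
\]
The strips are disjoint, so \eqref{resist} and the Cauchy--Schwarz inequality give
\[
\I_0(\nu-\mu)\le\Big(\sum_km_k^2\Big(\frac{|\xi_k|}{h_k}+C\Big)\Big)^{1/2}\big(2\pi\,\I_0(\nu-\mu)\big)^{1/2}.
\]
Since $h_k=\pi m_k$, this means that
\[
\I_0(\nu-\mu)\le2\sum_km_k|\xi_k|+C/N .
\]
On the other hand, $U=-2|\xi|$ is concave in each strip, so $\int U\,\d\nu\le-2\sum_km_k|\xi_k|$. The two sums cancel in \eqref{expand}, which proves \eqref{key}.

\paragraph{Proof of (c).}
The functions $\Re V$, and $\log|x-y|$ for $y\notin S_k$, are harmonic in $S_k$. Their $\nu_k$-means therefore equal their values at $y_k$. The function
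\[
\log\Big|\frac{x(\zeta)-x(\zeta')}{\zeta-\zeta'}\Big|
\]
is harmonic in each variable, because the embedding is univalent. Hence $\I_0(\nu_k)=-\log\varrho_k$, and we have the exact formula
\[
\I_V(\nu)=\sum_{k\ne l}m_km_l\log\frac1{|y_k-y_l|}-\sum_km_k^2\log\varrho_k+\sum_km_k\Re V(y_k).
\]

We have $N^2m_km_l=1+\mathcal O(1/N)$ and $N^2m_k=N+\mathcal O(1)$. By \eqref{koebe},
\[
\big|\log|y_k-y_l|\big|+|\log\varrho_k|\le C\big(\log N+\log(2+|y_k|)+\log(2+|y_l|)\big).
\]
Comparing $\E(y)$ with $N^2\I_V(\nu)$ and using \eqref{key}, we obtain
\begin{equation}\label{fine}
\E(y)\le N^2\I+C_1N\log N+C_1\sum_k|y_k|^d .
\end{equation}
Parts (a) and (b) also give the crude bound
\begin{equation}\label{crude}
\E(y)\le C_2N^2\log N-c_2N\sum_k|y_k|^d .
\end{equation}
Take the convex combination of \eqref{fine} and \eqref{crude} in which the latter has weight $(C_1+1)/(c_2N)$. The result is (c).
\QED

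\begin{thebibliography}{BBDY22}
\small
\bibitem[BBDY22]{BBDY} A. Barhoumi, P. Bleher, A. Dea\~no, M. Yattselev, Investigation of the two-cut phase region in the complex cubic ensemble of random matrices, J. Math. Phys. 63 (2022).
\bibitem[Be07]{Be07} M. Bertola, Biorthogonal polynomials for two-matrix models with semiclassical potentials, J. Approx. Theory 144 (2007).
\bibitem[Be11]{Be11} M. Bertola, Boutroux curves with external field: equilibrium measures without a minimization problem, arXiv:0705.3062.
\bibitem[BB15]{BB15} M. Bertola, T. Bothner, Zeros of large degree Vorob'ev--Yablonski polynomials via a Hankel determinant identity, Int. Math. Res. Not. (2015), arXiv:1401.1408.
\bibitem[BCG22]{BCG} M. Bertola, E. Chavez-Heredia, T. Grava, Exactly solvable anharmonic oscillator, degenerate orthogonal polynomials and Painlev\'e II, arXiv:2203.16889.
\bibitem[BMo09]{BMo09} M. Bertola, M. Y. Mo, Commuting difference operators, spinor bundles and the asymptotics of orthogonal polynomials with respect to varying complex weights, Adv. Math. 220 (2009).
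\bibitem[BG24]{BG24} G. Borot, A. Guionnet, Asymptotic expansion of matrix models in the multi-cut regime, Forum Math. Sigma 12 (2024).
\bibitem[BM14]{BM14} R. Buckingham, P. Miller, Large-degree asymptotics of rational Painlev\'e-II functions: noncritical behaviour, Nonlinearity 27 (2014).
\bibitem[CM95]{CM95} K. Cho, K. Matsumoto, Intersection theory for twisted cohomologies and twisted Riemann's period relations I, Nagoya Math. J. 139 (1995).
\bibitem[Da91]{Da91} F. David, Phases of the large-$N$ matrix model and non-perturbative effects in 2d gravity, Nuclear Phys. B 348 (1991).
\bibitem[Ey19]{Ey19} B. Eynard, Solutions of loop equations are random matrices, arXiv:1909.09372.
\bibitem[GR87]{GR87} A. A. Gonchar, E. A. Rakhmanov, Equilibrium distributions and degree of rational approximation of analytic functions, Mat. Sb. 134 (1987).
\bibitem[GKL24]{GKL} A. Guionnet, K. Kozlowski, A. Little, Asymptotic expansion of the partition function for $\beta$-ensembles with complex potentials, arXiv:2411.10610.
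\bibitem[GuR26]{GR26} D. Guzzetti, D. Rachenkov, Generalized Hermite polynomials and spectral degeneracies of a singular sextic oscillator, arXiv:2606.30357.
\bibitem[H\"o90]{Ho90} L. H\"ormander, An Introduction to Complex Analysis in Several Variables, 3rd ed., North-Holland, 1990.
\bibitem[H\"o94]{Ho94} L. H\"ormander, Notions of Convexity, Birkh\"auser, 1994.
\bibitem[KS15]{KS15} A. B. J. Kuijlaars, G. L. F. Silva, S-curves in polynomial external fields, J. Approx. Theory 191 (2015), 1--37.
\bibitem[MMT00]{MMT00} H. Majima, K. Matsumoto, N. Takayama, Quadratic relations for confluent hypergeometric functions, Tohoku Math. J. 52 (2000).
\bibitem[Ph83]{Ph83} F. Pham, Vanishing homologies and the $n$ variable saddlepoint method, Proc. Sympos. Pure Math. 40, Part 2 (1983).
\bibitem[Ra12]{Ra12} E. A. Rakhmanov, Orthogonal polynomials and $S$-curves, Contemp. Math. 578 (2012).
\bibitem[ST22]{ST22} B. Shapiro, M. Tater, On spectral asymptotic of quasi-exactly solvable quartic potential, Anal. Math. Phys. 12 (2022), arXiv:1412.3026.
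\bibitem[St84]{St84} K. Strebel, Quadratic Differentials, Springer, 1984.
\end{thebibliography}
\end{document}
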